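\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\R}{\mathbb{R}}\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}\newcommand{\E}{\mathbb{E}}
\newcommand{\mA}{\mathcal{A}}\newcommand{\mL}{\mathcal{L}}\newcommand{\mH}{\mathcal{H}}
\newcommand{\La}{\Lambda}\newcommand{\w}{\omega}\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}\renewcommand{\i}{\mathrm{i}}\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\sE}{\mathsf{E}}\newcommand{\sP}{\mathsf{P}}\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Quantized Hall conductance without a spectral gap:\\ interacting fermions in a gapless medium}
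\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a band insulator on $\Z^2$ whose electrons interact weakly with each other, with Mott-localized electrons, and with an arbitrary neutral medium. Nothing is assumed about the spectrum of the coupled system. The medium may be strongly interacting, disordered, critical or symmetry broken. We prove that every ground state has a well-defined Hall conductance and that it equals the Chern number of the band. Apart from magnetization currents, the ground state current along a potential step obeys Ohm's law with this conductance and with no remainder. The Kubo formula gives the same value whenever the static polarizability is finite. These results rest on an exact decoupling theorem: one locally generated automorphism removes all virtual charge excitations from all ground states.
\end{abstract}

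\section{Introduction}

The mathematical theory of the quantum Hall effect for interacting particles is built on the spectral gap. A gap is the hypothesis of the quantization theorems on the torus \cite{HM,BBDF} and in the plane \cite{KS,BCFO,Dr}, and of the near linearity of the Hall current \cite{W,TW}. The results for weakly interacting band insulators \cite{GMP,M} concern a regime in which the gap persists. A real sample, however, has no gap. Its spins and its lattice have excitations of arbitrarily small energy, and these couple to the electrons. One expects this to be harmless as long as the soft modes carry no charge. The difficulty is that the soft modes can have an arbitrarily complicated ground state, for which no expansion and no decay of correlations is available.

In this paper we prove the expected statement in the integer case. We consider Hamiltonians
\begin{equation}\label{eq:H}
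H=H_{\rm band}+H_{\rm Mott}+H_{\rm med}+\lambda V .
\end{equation}
Here $H_{\rm band}$ describes free electrons with a one-body gap and Fermi projection $\Pi$, and need not be periodic. The term $H_{\rm Mott}$ is an on-site repulsion that fixes the charge, but not the spin, of a second set of orbitals. The medium $H_{\rm med}$ is \emph{any} short-range Hamiltonian of neutral degrees of freedom, of any strength. Finally, $V$ is any short-range charge conserving interaction among all of these, and $\lambda$ is small. Examples are a Chern insulator with Kondo coupling to a Heisenberg magnet, a spin liquid or a neutral Fermi sea, and a multi-orbital Hubbard model with one Chern band and one Mott band.

Let us describe the results. Write $\La_1,\La_2$ for the charges of the right and upper half-planes. For a gapped ground state, Teufel and Wesle \cite{TW} express the Hall conductance as $\w(\i[\La_2^{\rm OD},\La_1^{\rm OD}])$. The off-diagonal parts $\La_j^{\rm OD}$ are obtained from a quasi-local inverse of the Liouvillian, which is where the gap enters. We show that off-diagonal parts $K^1,K^2$, localized along the two axes, exist for every ground state $\w$ of \eqref{eq:H}, and that
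\begin{equation}\label{eq:intro}
\sigma(\w):=\w(\i[K^2,K^1])=\frac{\Ch(\Pi)}{2\pi},\qquad \Ch(\Pi)\in\Z
\end{equation}
(Theorem~\ref{thm:quant}). Moreover,
\begin{itemize}
\item the system has a charge gap, and its ground states do not change with the chemical potential (Theorem~\ref{thm:charge});
\item in every ground state of $H+\eps\La_1$, the current along the step is a magnetization current plus \emph{exactly} $\eps\Ch(\Pi)/2\pi$, and the magnetization current drops out of the response if the state far from the step is unchanged (Theorem~\ref{thm:ohm});
\item the Kubo conductance at switching rate $\eta$ is $\Ch(\Pi)/2\pi+\eta\chi(\eta)$, where $\chi$ is the susceptibility of a quasi-local polarization (Theorem~\ref{thm:kubo}).
\end{itemize}

All of this follows from Theorem~\ref{thm:dec}. It provides a locally generated automorphism $\gamma$ such that, for every ground state $\w$, the band electrons in $\w\circ\gamma$ are exactly in their Fermi sea and the Mott orbitals have exactly their nominal charge. In particular, all ground states of the strongly repulsive half-filled Hubbard model are quasi-locally dressed spin states. This is a precise form of Kohn's picture of the insulating state \cite{Ko}.

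The proof has two steps. First, the positivity of the GNS Hamiltonian, without any gap, shows that the operators which annihilate charge excitations at $\lambda=0$ can be deformed slightly so that they annihilate every ground state. The deformed operators satisfy no useful algebraic relations. Second, a Newton iteration shows that any state annihilated by such a deformation is the image of an undeformed one.

Finally, we compare with earlier work. The usual tool for eliminating gapped degrees of freedom is the Schrieffer--Wolff transformation, which block-diagonalizes the Hamiltonian. For extended systems with a degenerate low-energy sector it is controlled only up to a small but extensive remainder \cite{DFFR,BDL,ADHH}, and such a remainder can change a gapless ground state completely. Convergent schemes such as \cite{BHM} require a low-energy sector with no local degrees of freedom. The results of \cite{HTW,BDDF} allow gapless modes, but only far from the region of interest. We avoid the problem by transforming the ground states and never block-diagonalizing $H$. The energy filter in the first step goes back to Hastings \cite{Ha}, and Newton iteration with growing cutoffs to Moser \cite{Mo}. The idea of defining the Hall conductance from off-diagonal parts, and the proofs of Lemmas~\ref{lem:indep} and~\ref{lem:CS}, are taken from \cite{KS,TW}.

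We do not treat fractional Hall states, or media with unbounded local variables such as harmonic phonons. We also do not claim that $\eta\chi(\eta)\to0$ for every medium.

\section{Mathematical setup}

Let $\mA$ be the CAR algebra generated by $c_{x,i}$, with $x\in\Z^2$ and $i$ in a finite set $I_{\rm b}\sqcup I_{\rm M}\sqcup I_0$ of band, Mott and neutral orbitals. Any of the three sets may be empty. Quantum spins can be represented by bilinears in neutral orbitals. The charge at $x$ is
\[
n_x:=\sum_{i\in I_{\rm b}\cup I_{\rm M}}c_{x,i}^*c_{x,i},
\]
and gauge transformations always refer to this charge. We write $|x|$ for the maximum norm, $B_r(x)$ for the box of radius $r$ around $x$, and $\mA_X$ for the algebra of $X\subseteq\Z^2$. The trace-preserving conditional expectation $\E_X:\mA\to\mA_X$ is positive and contractive, and it commutes with parity and with gauge transformations. As in \cite{TW}, put
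\[
\norm{A}_{\nu,x}:=\norm{A}+\sup_{k\in\N_0}(1+k)^\nu\,\norm{A-\E_{B_k(x)}A}.
\]
Let $\mA_\infty$ be the set of operators for which all these norms are finite, and $D_\infty$ its even, gauge-invariant part.

\begin{definition}
An \emph{interaction} is a family $\Phi=(\Phi_x)_{x\in\Z^2}$ of self-adjoint elements of $D_\infty$ with $\norm{\Phi}_\nu:=\sup_x\norm{\Phi_x}_{\nu,x}<\infty$ for all $\nu$. Its Liouvillian is $\mL_\Phi A:=\sum_x[\Phi_x,A]$. For $j\in\{1,2\}$, we say that $\Phi$ \emph{lies along} $\partial_j$ if $\sup_x(1+|x_j|)^m\norm{\Phi_x}_{\nu,x}<\infty$ for all $\nu,m$.
\end{definition}

Decomposing each $\Phi_x$ over boxes gives a super-polynomially decaying interaction in the usual sense. For bounded $f:\Z^2\to\R$ let $\La_f:=(f(x)n_x)_x$. We write $N$ if $f=1$, and $\La_j$ if $f$ is the indicator function of $\{x_j\ge0\}$.

We use the following known estimates. Parts (i) and (iii) are \cite[Lemmas 2.3 and A.4]{TW}; the proof of (i) only needs that even operators commute with operators of disjoint support. Part (ii) is \cite[Lemma 2.10]{BTW}, a consequence of the Lieb--Robinson bounds of \cite{TWe}.

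\begin{lemma}\label{lem:loc}
Let $\nu,m\in\N_0$.
\begin{itemize}
\item[(i)] If $A,B\in\mA_\infty$ and one of them is even, then
\[
\norm{[A,B]}_{\nu,x}\le C\,\norm{A}_{\nu+m,y}\norm{B}_{\nu+m,x}\,(1+|x-y|)^{-m}.
\]
\item[(ii)] Let $v\mapsto\Phi^v$ be a termwise continuous family of interactions on an interval, bounded in every norm. There is a unique cocycle of automorphisms with $\partial_v\alpha_{u,v}A=\alpha_{u,v}\,\i\mL_{\Phi^v}A$. It satisfies $\norm{\alpha_{u,v}A}_{\nu,x}\le C(1+|u-v|)^p\norm{A}_{\nu,x}$ for $A\in\mA_\infty$, where $C$ and $p$ depend only on $\nu$ and on the bounds for $\Phi$.
\item[(iii)] If $A\in D_\infty$, then $\norm{\mL_{\La_j}A}_{\nu,x}\le C\norm{A}_{\nu+m+3,x}(1+|x_j|)^{-m}$.
\end{itemize}
\end{lemma}

The automorphisms in (ii) are called \emph{locally generated}. They commute with gauge transformations. By (iii), $\nabla_j\Phi:=(-\i\mL_{\La_j}\Phi_x)_x$ is an interaction along $\partial_j$, and the Jacobi identity gives
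\begin{equation}\label{eq:jac}
[\,\i\mL_\Phi,\mL_{\La_j}]=\mL_{\nabla_j\Phi}.
\end{equation}
If $K$ lies along $\partial_1$ and $K'$ along $\partial_2$, then $\sum_{x,y}\norm{[K_x,K'_y]}<\infty$ by (i). This justifies the exchanges of summation below.

A state $\w$ is a \emph{ground state} of an interaction $H$ if $\w(A^*\mL_HA)\ge0$ for all $A\in\mA_\infty$. Equivalently, $\w$ is invariant under $\tau_t=\e^{\i t\mL_H}$, and in its GNS representation $\tau_t(A)\Omega=\e^{\i t\hat H}A\Omega$ with $\hat H\ge0$ \cite[Proposition 5.3.19]{BR}.

\section{Insulators in a neutral medium}

\begin{definition}\label{def:model}
Fix $g>0$. The Hamiltonian $H$ is given by \eqref{eq:H} with the following data.
\begin{itemize}
\item[(i)] $H_{\rm band}=\dd\Gamma(h)$, where $h$ is self-adjoint on $\ell^2(\Z^2,\C^{I_{\rm b}})$, satisfies $\norm{h(x,y)}\le C\e^{-c|x-y|}$, and has no spectrum in $(-g,g)$. We put $\Pi:=1_{(-\infty,0)}(h)$ and $\Pi^\perp:=1-\Pi$.
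\item[(ii)] $H_{\rm Mott}=U\sum_x(m_x-m)^2$, where $U\ge g$, $m_x$ counts the fermions in the Mott orbitals at $x$, and $m\in\{0,\dots,|I_{\rm M}|\}$.
\item[(iii)] $H_{\rm med}$ is an interaction involving only neutral orbitals, and $V$ is any interaction.
\end{itemize}
For $f:\Z^2\to[0,1]$ we put $H_\eps:=H+\eps\La_f$. We call $f$ a \emph{step} if, for some $\ell$, it equals $0$ for $x_1\le-\ell$ and $1$ for $x_1\ge\ell$.
\end{definition}

From now on constants may depend on the data (i)--(iii), but not on $\lambda,\eps\in[-1,1]$ or on $f$. By the Combes--Thomas estimate, the kernels of $\Pi$ and $|h|$ decay exponentially. For projections with this property
\[
\Ch(\Pi):=2\pi\i\,\tr\Pi\big[[\La_1,\Pi],[\La_2,\Pi]\big]
\]
is an integer \cite{ASS,EGS}. Here $\La_j$ denotes the one-body indicator function.

We next list the operators that annihilate a charge excitation at $\lambda=0$. For the band these are
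\[
b_{x,i,+}:=(\Pi^\perp c)_{x,i},\qquad b_{x,i,-}:=(\Pi c)_{x,i}^* .
\]
For the Mott orbitals at $x$, fix an occupation pattern $s_0$ with $m$ particles. For each pattern $s$ with $|s|\neq m$ particles, let $b_{x,s}$ be the matrix unit $|s_0\rangle\langle s|$ in the algebra of these orbitals.

We collect all these operators in a column $b=(b_p)$, and write $x_p$ for the site of the index $p$. They satisfy $\norm{b_p}\le1$ and are exponentially localized at $x_p$. Each $b_p$ removes a definite charge $\kappa_p$, that is, $[b_p,N]=\kappa_pb_p$, with $\kappa_p=\pm1$ or $\kappa_p=|s|-m$. Its parity is $(-1)^{\kappa_p}$. Let $\kappa:=\operatorname{diag}(\kappa_p)$ and $\bar\kappa:=\max_p|\kappa_p|$. For finite $X$ put
\[
\nu_x:=\sum_{x_p=x}b_p^*b_p,\qquad \mathcal N_X:=\sum_{x\in X}\nu_x .
\]
The CAR give
\begin{equation}\label{eq:rel}
\sP b=b,\qquad [b,\mathcal N_X]=\sP1_X\,b,\qquad [b,H_{\rm band}+H_{\rm Mott}+H_{\rm med}]=\sE\,b .
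\end{equation}
Here the numerical matrices are
\[
\sP:=\Pi^\perp\oplus\overline\Pi\oplus1,\qquad \sE:=|h|\oplus\overline{|h|}\oplus\operatorname{diag}\big(U(|s|-m)^2\big),
\]
and the bar denotes complex conjugation. Both decay exponentially and commute with $\kappa$. The matrix $\sP$ is an orthogonal projection, and $\sE\ge g$.

\begin{definition}
A state $\varphi$ is \emph{frozen} if $\varphi(b_p^*b_p)=0$ for all $p$.
\end{definition}

In a frozen state the band electrons form the Fermi sea of $\Pi$, and $m_x=m$ at every site. The state of the Mott spins and of the medium is arbitrary.

\section{Off-diagonal parts without a gap}

\begin{definition}
A state $\w$ is \emph{insulating} if for $j=1,2$ there is an interaction $K^j$ along $\partial_j$ such that
\begin{equation}\label{eq:OD}
\w(\mL_{\La_j}A)=\w(\mL_{K^j}A)\qquad\text{for all }A\in D_\infty .
\end{equation}
We call $K^j$ an \emph{off-diagonal part} of $\La_j$. The \emph{Hall conductance} of $\w$ is
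\[
\sigma(\w):=\sum_{x,y}\w(\i[K^2_x,K^1_y]).
\]
\end{definition}

Physically, $K^j$ is the polarization across the line $\partial_j$. For a gapped ground state one may take $K^j=\La_j^{\rm OD}$, so that $\sigma$ is the conductance of \cite{TW}.

\begin{lemma}\label{lem:indep}
The number $\sigma(\w)$ does not depend on the choice of $K^1$ and $K^2$.
\end{lemma}
\begin{proof}
Summing first over $x$, or first over $y$, and using \eqref{eq:OD}, we find
\begin{equation}\label{eq:two}
\sigma(\w)=\sum_y\w(\i\mL_{\La_2}K^1_y)=-\sum_x\w(\i\mL_{\La_1}K^2_x).
\end{equation}
The first expression does not contain $K^2$, and the second does not contain $K^1$.
\end{proof}

\begin{lemma}\label{lem:frozen}
Frozen states are gauge invariant and insulating. They have common off-diagonal parts, and their Hall conductance is $\Ch(\Pi)/2\pi$.
\end{lemma}
\begin{proof}
Let $k^j:=\Pi\La_j\Pi^\perp+\Pi^\perp\La_j\Pi$. Its kernel decays exponentially away from the diagonal and away from $\partial_j$. So $K^j_x:=\frac12\dd\Gamma(1_xk^j+k^j1_x)$ defines an interaction along $\partial_j$. Put $\bar n_x:=\sum_{x_p=x}\kappa_pb_p^*b_p$. Up to a constant, this operator equals $\dd\Gamma(\Pi1_x\Pi+\Pi^\perp1_x\Pi^\perp)+m_x$. Therefore
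\begin{equation}\label{eq:nbar}
\mL_N=\sum_x[\bar n_x,\cdot\,],\qquad \mL_{\La_j}-\mL_{K^j}=\sum_{x_j\ge0}[\bar n_x,\cdot\,],
\end{equation}
as one checks on the generators $c_{y,i}$. If $\varphi$ is frozen, then $\varphi([\bar n_x,A])=0$ for all $A$ by the Cauchy--Schwarz inequality. This gives gauge invariance and \eqref{eq:OD}. Finally,
\[
\sigma(\varphi)=\i\tr\Pi[k^2,k^1]=\i\tr\Pi\big[[\La_1,\Pi],[\La_2,\Pi]\big],
\]
because $\Pi k^jk^l\Pi=-\Pi[\La_j,\Pi][\La_l,\Pi]\Pi$.
\end{proof}

\section{Main results}

The first theorem says that the charge excitations can be eliminated exactly. It also fixes the constant $\lambda_0$ that is used in the rest of this section.

\begin{theorem}\label{thm:dec}
There is $\lambda_0>0$ with the following property. For all $|\lambda|,|\eps|\le\lambda_0$ and all $f:\Z^2\to[0,1]$ there is a locally generated automorphism $\gamma_\eps$ such that $\w\circ\gamma_\eps$ is frozen for every ground state $\w$ of $H_\eps$.
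\end{theorem}
\begin{proof}
Lemma~\ref{lem:lower} provides operators $a_p^\eps$ with $\w(a_p^{\eps*}a_p^\eps)=0$ for every ground state $\w$ of $H_\eps$. They are localized uniformly in $\lambda,\eps,f$, and they satisfy $\norm{a^\eps_p-b_p}\le C(|\lambda|+|\eps|)$. Choose $\lambda_0\le\min\{1,g/(8\bar\kappa)\}$ so small that this bound is at most the constant $\delta_0$ of Lemma~\ref{lem:dec}. That lemma then gives $\gamma_\eps$.
\end{proof}

\begin{theorem}\label{thm:quant}
For $|\lambda|,|\eps|\le\lambda_0$, every ground state $\w$ of $H_\eps$ is insulating, with off-diagonal parts that do not depend on $\w$, and
\[
2\pi\,\sigma(\w)=\Ch(\Pi)\in\Z .
\]
\end{theorem}
\begin{proof}
We have $\w=\varphi\circ\gamma_\eps^{-1}$ with $\varphi$ frozen, and $\gamma_\eps^{-1}$ is locally generated. Now apply Lemma~\ref{lem:frozen} and the Chern--Simons Lemma~\ref{lem:CS}.
\end{proof}

Next we show that charge is gapped, although the energy need not be.

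\begin{theorem}\label{thm:charge}
Let $|\lambda|\le\lambda_0$. The Hamiltonians $H+\mu N$ with $|\mu|\le\lambda_0$ all have the same ground states. These are gauge invariant. In their GNS representations, the generators $\hat H_\mu$ of the dynamics and $\hat N$ of the gauge group satisfy $\hat H_\mu\ge\frac{g}{4\bar\kappa}|\hat N|$.
\end{theorem}
\begin{proof}
Take $f=1$ and $\eps=\mu$, and write $a_p$ and $\gamma$ for the corresponding objects. Let $\w$ be a ground state of $H+\mu N$. It is gauge invariant by Theorem~\ref{thm:dec} and Lemma~\ref{lem:frozen}. So $\hat N$ exists, has integer spectrum, and commutes with $\hat H_\mu$.

We first claim that a vector $\psi$ annihilated by all $a_p$ satisfies $\hat N\psi=0$. By Lemma~\ref{lem:dec}, both $\psi$ and $\Omega$ are annihilated by all $\gamma(b_p)$. Since $\gamma$ commutes with $\mL_N$, \eqref{eq:nbar} gives $\hat NA\Omega=\sum_x\gamma(\bar n_x)A\Omega$ for $A\in\mA_\infty$. Hence $\langle\psi,\hat NA\Omega\rangle=0$. The claim follows because $\mA_\infty\Omega$ is a core for $\hat N$.

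Let $\mH_j$ be the spectral subspace of $\hat H_\mu$ for $[0,jg/4)$. By Lemma~\ref{lem:lower}, $a_p\mH_j\subseteq\mH_{j-1}$, where $\mH_0=\{0\}$. We show by induction that $|\hat N|\le(j-1)\bar\kappa$ on $\mH_j$. For $j=1$ this is the claim. Let $\psi\in\mH_{j+1}$ have charge $q$ with $|q|>j\bar\kappa$. Then $a_p\psi\in\mH_j$ has charge $q-\kappa_p$, and so vanishes by the induction hypothesis. The claim now forces $\psi=0$.

This proves the operator inequality. It implies $\hat H_\mu+(\mu'-\mu)\hat N\ge0$ for $|\mu'|\le\lambda_0$. So $\w$ is also a ground state of $H+\mu'N$.
\end{proof}

We turn to the response. The current into the upper half-plane is the interaction $J:=\nabla_2H$, formally $\i[H,\La_2]$. It is the same for $H$ and $H_\eps$. We say that two states \emph{agree far from the step} if, for every $r$, the norm of their difference on $\mA_{B_r((R,0))}$ tends to $0$ as $R\to\pm\infty$.

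\begin{theorem}\label{thm:ohm}
Let $|\lambda|\le\lambda_0$. There are observables $M_R=M_R^+-M_R^-$, $R\in\N$, which depend only on $H$ and satisfy $\sup_R\norm{M_R^\pm}_{\nu,(\pm R,0)}<\infty$ for all $\nu$, such that the following holds. For every step $f$, every $|\eps|\le\lambda_0$ and every ground state $\w_\eps$ of $H_\eps$,
\begin{equation}\label{eq:ohm}
\lim_{R\to\infty}\Big(\sum_{|x_1|\le R}\w_\eps(J_x)-\w_\eps(M_R)\Big)=\eps\,\frac{\Ch(\Pi)}{2\pi}.
\end{equation}
In particular, if $\w_\eps$ agrees far from the step with a ground state $\w_0$ of $H$, then
\begin{equation}\label{eq:ohm2}
\Delta J_\eps:=\lim_{R\to\infty}\sum_{|x_1|\le R}\big(\w_\eps(J_x)-\w_0(J_x)\big)=\eps\,\frac{\Ch(\Pi)}{2\pi}.
\end{equation}
This agreement is automatic if $H$ is periodic and has a unique, possibly gapless, ground state.
\end{theorem}
\begin{proof}
Let $K^\eps$ be the off-diagonal part of $\La_2$ constructed for $H_\eps$ in Theorem~\ref{thm:quant}. Let $W:=\{x:|x_1|\le R\}$ and
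\[
M_R^\eps:=\sum_{x,y}\big(1_W(x)-1_W(y)\big)\,\i[H_x,K^\eps_y],\qquad M_R:=M_R^0 .
\]
The commutators decay faster than any power of $|x-y|$ and of $|y_2|$. Writing $1_W=1_{\{x_1\le R\}}-1_{\{x_1<-R\}}$ therefore gives the decomposition $M_R=M_R^+-M_R^-$.

By \eqref{eq:OD} and by $\w_\eps\circ\mL_{H_\eps}=0$, respectively,
\[
\sum_y\w_\eps(\i[H_x,K^\eps_y])=\w_\eps(J_x),\qquad \sum_x\w_\eps(\i[H_x,K^\eps_y])=-\eps\,\w_\eps(\i\mL_{\La_f}K^\eps_y).
\]
Sum the first identity over $x\in W$ and the second over $y\in W$, and subtract. This gives
\[
\sum_{x\in W}\w_\eps(J_x)-\w_\eps(M_R^\eps)=-\eps\sum_{y\in W}\w_\eps(\i\mL_{\La_f}K^\eps_y).
\]
Let $R\to\infty$. In the limit we may replace $\La_f$ by $\La_1$. Indeed, their difference lies along $\partial_1$, and $\sum_y\w_\eps([n_x,K^\eps_y])=-\w_\eps(\mL_{\La_2}n_x)=0$ for each $x$. By \eqref{eq:two} and Theorem~\ref{thm:quant}, the right side therefore tends to $\eps\Ch(\Pi)/2\pi$.

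By Lemma~\ref{lem:asym}, $\norm{K^\eps_y-K^0_y}\to0$ as $|y_1|\to\infty$. Dominated convergence gives $\norm{M_R^\eps-M_R}\to0$, and \eqref{eq:ohm} follows. Subtracting the case $\eps=0$ and using the localization of $M_R^\pm$ yields \eqref{eq:ohm2}.

For the last statement, translate $\w_\eps$ by periods of $H$ in the first direction. Every weak-$*$ limit point of these translates at infinity is a ground state of $H$ or of $H+\eps N$. By Theorem~\ref{thm:charge} and uniqueness it equals $\w_0$, and $\w_0$ is periodic.
\end{proof}

The last theorem concerns the dynamical response. Suppose that the potential $\eps\e^{\eta t}\La_1$ is switched on from $t=-\infty$ in a ground state $\w$ of $H$. The first-order coefficient of the current at time $0$ is the Kubo conductance
\[
\sigma_{\rm Kubo}(\eta):=\int_0^\infty\dd t\,\e^{-\eta t}\,r(t),\qquad r(t):=\sum_x\w(\i\mL_{\La_1}\tau_tJ_x).
\]
The response of the polarization $K^2$ to a force coupled to $K^1$ is, in the same way,
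\[
\chi(\eta):=\int_0^\infty\dd t\,\e^{-\eta t}\sum_{x,y}\w(\i[K^1_y,\tau_tK^2_x]).
\]
By Lemma~\ref{lem:loc}, these sums converge absolutely and grow at most polynomially in $t$.

\begin{theorem}\label{thm:kubo}
For $|\lambda|\le\lambda_0$, every ground state of $H$, and every $\eta>0$,
\[
\sigma_{\rm Kubo}(\eta)=\frac{\Ch(\Pi)}{2\pi}+\eta\,\chi(\eta).
\]
In particular, $\sigma_{\rm Kubo}(\eta)\to\Ch(\Pi)/2\pi$ as $\eta\to0$ whenever the polarizability $\chi(\eta)$ stays bounded.
\end{theorem}
\begin{proof}
By \eqref{eq:OD} and the invariance of $\w$,
\[
r(t)=\sum_{x,y}\w(\i[K^1_y,\tau_tJ_x])=-\sum_y\w(\i\mL_J\,\tau_{-t}K^1_y).
\]
For $A\in D_\infty$, equations \eqref{eq:jac} and \eqref{eq:OD} and $\w\circ\mL_H=0$ give $\w(\mL_JA)=-\i\,\w(\mL_{K^2}\mL_HA)$. Hence $r=-c'$, where
\[
c(t):=\sum_y\w(\i\mL_{K^2}\tau_{-t}K^1_y)=\sum_{x,y}\w(\i[\tau_tK^2_x,K^1_y]).
\]
Integrate by parts and use $c(0)=\sigma(\w)$ and Theorem~\ref{thm:quant}.
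\end{proof}

\appendix

\section{Lowering operators}

Fix a Schwartz function $w$ such that $\hat w(s):=\int w(t)\e^{\i ts}\,\dd t$ is supported in $[-g/4,g/4]$ and $\hat w(0)=1$. Let $|\eps|\bar\kappa\le g/2$, and let $\tau^\eps$ be the dynamics of $H_\eps$. Define
\begin{equation}\label{eq:a}
\sE_\eps:=\sE+\eps\operatorname{diag}\big(\kappa_pf(x_p)\big)\ge\frac g2,\qquad a^\eps:=\int_\R\dd t\,w(t)\,\e^{\i t\sE_\eps}\,\tau^\eps_t(b).
\end{equation}

\begin{lemma}\label{lem:lower}
\begin{itemize}
\item[(i)] The operator $a_p^\eps$ has the charge and parity of $b_p$. For each $\nu$, the norms $\norm{a^\eps_p}_{\nu,x_p}$ are bounded uniformly in $p,\lambda,\eps,f$.
\item[(ii)] $\norm{a^\eps_p-b_p}\le C(|\lambda|+|\eps|)$.
\item[(iii)] In the GNS representation of any ground state of $H_\eps$, the operator $a^\eps_p$ lowers the energy by at least $g/4$. In particular, $a^\eps_p\Omega=0$.
\item[(iv)] If $f=1$, then $a^\eps=a^0$.
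\end{itemize}
\end{lemma}
\begin{proof}
For a matrix $\mathsf A$ put
\[
\norm{\mathsf A}_\zeta:=\sup_p\sum_q|\mathsf A_{pq}|\,\e^{\zeta|x_p-x_q|}.
\]
This norm is submultiplicative. We fix $\zeta>0$ so that it is finite for $\sE$ and $\sP$. Then $\norm{\e^{\i t\sE_\eps}}_\zeta\le\e^{C|t|}$, and the entries of $\e^{\i t\sE_\eps}$ are bounded by $1$. Splitting the sum at $|x_p-x_q|=C'(1+|t|)$ gives
\[
\sum_q|(\e^{\i t\sE_\eps})_{pq}|\,(1+|x_p-x_q|)^\nu\le C_\nu(1+|t|)^{\nu+2}.
\]
Together with Lemma~\ref{lem:loc}(ii) and $[\sE_\eps,\kappa]=0$, this proves (i).

By \eqref{eq:rel}, the entries of $v:=[b,H_\eps]-\sE_\eps b$ have norm at most $C(|\lambda|+|\eps|)$. Moreover,
\[
\partial_t\,\e^{\i t\sE_\eps}\tau^\eps_t(b)=-\i\,\e^{\i t\sE_\eps}\tau_t^\eps(v).
\]
Since $\int w=1$, this proves (ii).

For (iii), write $a^\eps_p=\sum_q\int w_{pq}(t)\,\tau^\eps_t(b_q)\,\dd t$ with $w_{pq}(t):=w(t)(\e^{\i t\sE_\eps})_{pq}$. The Fourier transform $\hat w_{pq}(s)=\hat w(\sE_\eps+s)_{pq}$ vanishes for $s\ge-g/4$. So only energy transfers below $-g/4$ occur.

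Finally, for $f=1$ we have $\tau^\eps_t(b)=\e^{-\i t\eps\kappa}\tau^0_t(b)$ and $\e^{\i t\sE_\eps}=\e^{\i t\sE}\e^{\i t\eps\kappa}$. This proves (iv).
\end{proof}

\section{Decoupling lemma}

This appendix does not refer to the Hamiltonian. It uses only the localization of $b$ and the first two relations in \eqref{eq:rel}.

\begin{lemma}\label{lem:dec}
Let $(C_\nu)_\nu$ be given. There is $\delta_0>0$ with the following property. Suppose that $a_p$ has the charge and parity of $b_p$, that $\norm{a_p}_{\nu,x_p}\le C_\nu$ for all $\nu$, and that $\norm{a_p-b_p}\le\delta_0$. Then there is a locally generated automorphism $\gamma$ such that $\w\circ\gamma$ is frozen for every state $\w$ with $\w(a_p^*a_p)=0$ for all $p$.
\end{lemma}

We begin with the semigroup generated by $\mathcal N_X$.

\begin{lemma}\label{lem:semi}
There is a non-increasing function $\theta(R)=\mathcal O(R^{-\infty})$ such that the following holds for all $R\in\N$, all finite $X$, and $0\le u\le T:=\sqrt R$.
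\begin{itemize}
\item[(i)] There are numbers $|M_{pq}|\le1$ with
\[
\Big\lVert b_p\,\e^{-u\mathcal N_X}-\e^{-u\mathcal N_X}\sum_{|x_q-x_p|\le R}M_{pq}\,b_q\Big\rVert\le\theta(R).
\]
\item[(ii)] If $B_R(x_p)\subseteq X$, then $\norm{b_p\,\e^{-T\mathcal N_X}}\le\theta(R)$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq:rel}, $b\,\e^{-u\mathcal N_X}=\e^{-u\mathcal N_X}M(u)\,b$, where
\[
M(u):=\e^{-u\sP1_X}\sP=\sP\,\e^{-u\sP1_X\sP}.
\]
The second form shows that $M(u)$ is a contraction. The first shows that $\norm{M(u)}_\zeta\le C\e^{Cu}$. So the terms with $|x_q-x_p|>R$ contribute at most $C\e^{C\sqrt R-\zeta R}$, which proves (i).

Next, $M'=-M+\sP1_{X^c}M$. If $B_R(x_p)\subseteq X$, then row $p$ of $M(T)-\e^{-T}\sP$ therefore has $\ell^1$ norm at most $CT\e^{CT-\zeta R}$. Since $\sP b=b$, this proves (ii).
\end{proof}

We enlarge $\theta$, depending only on $(C_\nu)$, so that $\theta(R)$ also bounds $\norm{b_p-\E_{B_R(x_p)}b_p}$ and $\norm{a_p-\E_{B_{R/2}(x_p)}a_p}$. For a family $a$ put $\sQ_X:=\sum_{x_p\in X}a_p^*a_p$. We say that $a$ has property $P(\delta,R)$ if
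\begin{equation}\label{eq:P}
\norm{b_p\psi}\le\delta+\delta^{-3}\,\big\lVert\sQ_{B_R(x_p)}^{1/2}\psi\big\rVert
\end{equation}
for all $p$ and all unit vectors $\psi$ in all representations of $\mA$. The next lemma is the Newton step.

\begin{lemma}\label{lem:step}
There is a constant $C_*\geq1$ with the following property. Let $R\in\N$ and $\delta\in(0,1)$ satisfy
\begin{equation}\label{eq:par}
C_*R^9\le\delta^{-1/2},\qquad\theta(R)\le\delta^{10}.
\end{equation}
Suppose that $a_p$ has the charge and parity of $b_p$, has norm at most $2$, and lies within $\theta(R)$ of $\mA_{B_R(x_p)}$. Suppose that $a$ has property $P(\delta,R)$. Then there are
\begin{itemize}
\item an interaction $\Phi$ with $\Phi_x\in\mA_{B_{5R}(x)}$ and $\norm{\Phi_x}\le C\sqrt R\,\delta$, and
\item a partition of $\Phi$ into four parts $\Phi^1,\dots,\Phi^4$,
\end{itemize}
such that $\beta:=\e^{-\i\mL_{\Phi^1}}\cdots\e^{-\i\mL_{\Phi^4}}$ and $\beta^{-1}$ enlarge supports by at most $80R$, and $\beta^{-1}(a)$ has property $P(\delta^{3/2},116R)$.
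\end{lemma}
\begin{proof}
\emph{Step 1: the generator.} Put $T:=\sqrt R$ and
\[
F_x:=\big(1+\delta^{-8}\sQ_{B_R(x)}\big)^{-1},\qquad G_x:=\nu_xF_x,\qquad s_x:=\int_0^T\dd u\;\e^{-u\mathcal N_{B_{4R}(x)}}\,G_x .
\]
These operators are even and gauge invariant. Since $\norm{\sQ_{B_R(x)}^{1/2}F_x}\le\delta^4$, property \eqref{eq:P} gives
\begin{equation}\label{eq:small}
\norm{b_pF_x}\le2\delta\quad\text{for }x_p=x,\qquad\norm{G_x}\le C\delta,\qquad\norm{s_x}\le CT\delta .
\end{equation}

The operator $\sQ_{B_R(x)}$ lies within $CR^2\theta(R)$ of the positive operator $\E_{B_{2R}(x)}\sQ_{B_R(x)}$. By the resolvent identity and \eqref{eq:par}, $G_x$ therefore lies within $CR^2\delta^2$ of an even element of $\mA_{B_{2R}(x)}$. Consequently
\begin{equation}\label{eq:comm}
\norm{[b_q,G_x]}\le CR^2\delta^2\qquad\text{if }|x_q-x|>3R .
\end{equation}
Similarly, by Duhamel's formula, $s_x$ lies within $CR^3\delta^2$ of $\mA_{B_{5R}(x)}$. Define
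\[
\Phi_x:=\E_{B_{5R}(x)}\big(\i(s_x-s_x^*)\big),\qquad\text{so that}\qquad\norm{\i\Phi_x+s_x-s_x^*}\le CR^3\delta^2 .
\]
Tile $\Z^2$ by squares of $10R\times10R$ sites, and colour them periodically with four colours in a $2\times2$ pattern. Let $\Phi^l$ consist of the $\Phi_x$ with $x$ of colour $l$. Different squares of one colour give disjoint supports. So each factor of $\beta$ enlarges supports by at most $20R$.

\emph{Step 2: reduction to a finite region.} Fix an index $p$, the site $y:=x_p$, and a unit vector $\psi$. Put
\[
e:=\big\lVert\sQ_{B_{116R}(y)}^{1/2}\psi\big\rVert,\qquad\rho:=\delta^2+\delta^{-4}e .
\]
We will prove
\begin{equation}\label{eq:goal}
\norm{\beta(b_p)\psi}\le CR^9\rho .
\end{equation}
If $C_*$ is at least this constant $C$, the right side is at most $\delta^{3/2}+\delta^{-9/2}e$. Composing the representation with $\beta^{-1}$ then gives the lemma.

Let $\Delta'$ be the union of the squares that meet $B_{100R}(y)$, and let $\Delta:=B_{114R}(y)$. Then $B_{4R}(x)\subseteq\Delta$ for all $x\in\Delta'$. On $\mA_{B_R(y)}$, the automorphism $\beta$ acts as $A\mapsto Z^*AZ$. Here $Z=Z_4Z_3Z_2Z_1$ and $Z_l:=\exp\big(\i\sum_{x\in\Delta'}\Phi^l_x\big)$. Moreover,
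\[
\Big\lVert Z-1-\i\sum_{x\in\Delta'}\Phi_x\Big\rVert\le\Big(\sum_{x\in\Delta'}\norm{\Phi_x}\Big)^2\le CR^5\delta^2 .
\]
Hence
\begin{equation}\label{eq:lin}
\norm{\beta(b_p)\psi}\le\Big\lVert b_p\psi-b_p\sum_{x\in\Delta'}s_x\psi\Big\rVert+\sum_{x\in\Delta'}\norm{s_x^*\psi}+CR^5\delta^2 .
\end{equation}

\emph{Step 3: terms of second order.} By \eqref{eq:P}, and because $z/(1+z)\le\sqrt z$ for $z\ge0$,
\begin{equation}\label{eq:vec}
\norm{b_q\psi}\le\rho/\delta\quad\text{for }x_q\in B_{115R}(y),\qquad\norm{G_x\psi-\nu_x\psi}\le C\rho\quad\text{for }x\in\Delta .
\end{equation}
We have
\[
s_x^*=\sum_{x_q=x}\int_0^T\dd u\,(b_qF_x)^*\,b_q\,\e^{-u\mathcal N_{B_{4R}(x)}}.
\]
By Lemma~\ref{lem:semi}(i), \eqref{eq:small} and \eqref{eq:vec}, we get $\norm{s_x^*\psi}\le CR^3\rho$. So the second term in \eqref{eq:lin} is at most $CR^5\rho$.

Now let $x,x_q\in\Delta$ with $|x_q-x|>4R$, let $X$ be finite, and let $u\le T$. Then
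\begin{equation}\label{eq:far}
\norm{b_q\,\e^{-u\mathcal N_X}G_x\psi}\le CR^4\rho .
\end{equation}
Indeed, Lemma~\ref{lem:semi}(i) moves $b_q$ through the semigroup. This produces at most $CR^2$ operators $b_{q'}$ with $|x_{q'}-x|>3R$. Each of them commutes with $G_x$ up to \eqref{eq:comm}, and $\norm{G_xb_{q'}\psi}\le C\delta\cdot\rho/\delta$.

\emph{Step 4: cancellation at first order.} Let $x\in\Delta'$ and $B:=B_{4R}(x)$. Duhamel's formula reads
\[
\big(\e^{-u\mathcal N_B}-\e^{-u\mathcal N_\Delta}\big)G_x\psi=\sum_{x_q\in\Delta\setminus B}\int_0^u\dd u'\;\e^{-(u-u')\mathcal N_\Delta}\,b_q^*\,b_q\,\e^{-u'\mathcal N_B}G_x\psi .
\]
By \eqref{eq:far}, its norm is at most $CTR^6\rho$. Integrating over $u$ and summing over $x$, we obtain
\[
\Big\lVert\sum_{x\in\Delta'}s_x\psi-\int_0^T\dd u\;\e^{-u\mathcal N_\Delta}\sum_{x\in\Delta'}G_x\psi\Big\rVert\le CR^9\rho .
\]
Apply $b_p$. The sites $x\in\Delta\setminus\Delta'$ satisfy $|x-y|>4R$. By \eqref{eq:far} with $q=p$, we may therefore extend the second sum to all $x\in\Delta$, at a cost $CR^7\rho$. By \eqref{eq:vec}, we may then replace $\sum_{x\in\Delta}G_x\psi$ by $\mathcal N_\Delta\psi$, at a cost $CR^3\rho$. Thus, up to an error $CR^9\rho$, the vector $b_p\sum_{x\in\Delta'}s_x\psi$ equals
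\[
b_p\int_0^T\dd u\;\e^{-u\mathcal N_\Delta}\mathcal N_\Delta\psi=b_p\psi-b_p\,\e^{-T\mathcal N_\Delta}\psi .
\]
The last term has norm at most $\theta(R)\le\rho$ by Lemma~\ref{lem:semi}(ii). Inserting this into \eqref{eq:lin} proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dec}]
Let $r(\delta)$ be the least positive integer with $\theta(r(\delta))\le\delta^{10}$. For $\delta_0\le1/2$ put
\[
\delta_{k+1}:=\delta_k^{3/2},\qquad R_k:=400^k\,r(\delta_k).
\]
Then $R_{k+1}\ge400R_k$. Since $\theta$ decays faster than any power, for every $\xi>0$ there is $C_\xi$, independent of $k$ and $\delta_0$, such that
\begin{equation}\label{eq:scales}
R_k\le C_\xi\,\delta_k^{-\xi}.
\end{equation}
Fix $\delta_0$ so small that every pair $(R_k,\delta_k)$ satisfies \eqref{eq:par}.

We construct automorphisms $\gamma_k=\beta_0\cdots\beta_{k-1}$ such that $\gamma_k^{-1}(a)$ has property $P(\delta_k,R_k)$. For $k=0$ this follows from $\norm{a_p-b_p}\le\delta_0$. Suppose that $\gamma_k$ has been constructed. Its inverse enlarges supports by at most $80\sum_{l<k}R_l\le R_k/2$. So $\gamma_k^{-1}(a_p)$ lies within $\theta(R_k)$ of $\mA_{B_{R_k}(x_p)}$. Lemma~\ref{lem:step} then provides $\beta_k$ and its generator $\Phi^{(k)}$, and $\gamma_{k+1}^{-1}(a)=\beta_k^{-1}\gamma_k^{-1}(a)$ has property $P(\delta_{k+1},R_{k+1})$.

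Run the four factors of $\beta_k$ one after the other during the interval $[1-2^{-k},1-2^{-k-1}]$, using continuous bump functions of integral one. On this interval the resulting generator $\Phi^v$ satisfies
\[
\norm{\Phi^v}_\nu\le C_\nu'\,2^kR_k^{\nu+1}\delta_k .
\]
By \eqref{eq:scales}, this tends to $0$ as $k\to\infty$, for every $\nu$. So $\Phi^v$, extended by zero at $v=1$, generates a cocycle on $[0,1]$. We put $\gamma:=\alpha_{0,1}$, so that $\gamma(A)=\lim_k\gamma_k(A)$ for all $A$.

If $\w(a_p^*a_p)=0$ for all $p$, apply $P(\delta_k,R_k)$ to the GNS vector of $\w\circ\gamma_k$. This gives $\w(\gamma_k(b_p^*b_p))\le\delta_k^2$. Letting $k\to\infty$ shows that $\w\circ\gamma$ is frozen.
\end{proof}

\section{Chern--Simons lemma}

The following is \cite[Lemma B.3]{TW} with the gap replaced by \eqref{eq:OD}.

\begin{lemma}\label{lem:CS}
Let $\varphi$ be insulating with off-diagonal parts $K^j$, and let $\alpha_v:=\alpha_{0,v}$ be generated by $\Phi^v$. Then $\varphi_v:=\varphi\circ\alpha_v$ is insulating with off-diagonal parts
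\begin{equation}\label{eq:Kv}
K^j_x(v):=\alpha_v^{-1}\Big(K^j_x+\int_0^v\dd u\;\alpha_u(\nabla_j\Phi^u)_x\Big),
\end{equation}
and $\sigma(\varphi_v)=\sigma(\varphi)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:loc}, $K^j(v)$ is an interaction along $\partial_j$, uniformly for bounded $v$. By \eqref{eq:jac},
\[
\partial_v\big(\alpha_v\mL_{\La_j}\alpha_v^{-1}\big)=\alpha_v\,\mL_{\nabla_j\Phi^v}\,\alpha_v^{-1}.
\]
Integration gives $\alpha_v(\mL_{\La_j}-\mL_{K^j(v)})\alpha_v^{-1}=\mL_{\La_j}-\mL_{K^j}$. This proves \eqref{eq:OD} for $\varphi_v$.

We may differentiate $\sigma(\varphi_v)=\sum_{x,y}\varphi\big(\i[\alpha_vK^2_x(v),\alpha_vK^1_y(v)]\big)$ term by term, since the derivatives are uniformly summable. Using \eqref{eq:OD} for $\varphi_v$, we get
\begin{align*}
\partial_v\sigma(\varphi_v)&=-\sum_x\varphi_v\big(\mL_{K^1(v)}\mL_{\La_2}\Phi^v_x\big)+\sum_y\varphi_v\big(\mL_{K^2(v)}\mL_{\La_1}\Phi^v_y\big)\\
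&=\sum_x\varphi_v\big([\mL_{\La_2},\mL_{\La_1}]\,\Phi^v_x\big)=0 .\qedhere
\end{align*}
\end{proof}

It remains to show that the off-diagonal parts far from a step do not feel it.

\begin{lemma}\label{lem:asym}
Let $f$ be a step and $|\lambda|,|\eps|\le\lambda_0$. Let $K^\eps$ be the off-diagonal part of $\La_2$ obtained from Lemma~\ref{lem:frozen} and \eqref{eq:Kv} with the automorphism $\gamma_\eps^{-1}$. Then $\norm{K^\eps_y-K^0_y}\to0$ as $|y_1|\to\infty$.
\end{lemma}
\begin{proof}
Consider families of operators indexed by sites and uniformly bounded in all the norms $\norm{\cdot}_{\nu,x}$. Write $A\simeq A'$ if $\sup_{|x_1|\ge L}\norm{A_x-A'_x}\to0$ as $L\to\infty$. The same convergence then holds in every norm, because $\norm{A}_{\nu,x}^2\le C\norm{A}\,\norm{A}_{2\nu,x}$. For two cocycles we have
\begin{equation}\label{eq:duh}
\alpha_{u,v}A-\alpha'_{u,v}A=\int_u^v\dd s\;\alpha_{u,s}\,\i\mL_{\Phi^s-\Phi'^s}\,\alpha'_{s,v}A .
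\end{equation}
Suppose that $\Phi^s\simeq\Phi'^s$ for all $s$ and that $A\simeq A'$. Then \eqref{eq:duh}, Lemma~\ref{lem:loc} and dominated convergence give $\alpha_{u,v}A\simeq\alpha'_{u,v}A'$.

We first show $a^\eps\simeq a^0$. Far to the left, $H_\eps=H$ and $\sE_\eps=\sE$. Apply \eqref{eq:duh} to $\tau^\eps_t$ and its matrix analogue to $\e^{\i t\sE_\eps}$. At fixed $t$, the difference between the integrands in \eqref{eq:a} for $\eps$ and for $0$ then tends to zero as the site $x_p$ moves to the left. The integrands are dominated by $C|w(t)|(1+|t|)^2$, so the same holds for the integrals. Far to the right we compare with the case $f=1$ instead, and use Lemma~\ref{lem:lower}(iv).

The iteration in Appendix~B uses the same scales $(R_k,\delta_k)$ for $a^\eps$ and $a^0$. By Step 1 of Lemma~\ref{lem:step}, $\Phi^{(k)}_x$ is a uniformly continuous function of the finitely many operators $\gamma_k^{-1}(a_p)$ with $x_p\in B_{R_k}(x)$. By induction on $k$, the generators of $\gamma_\eps$ and $\gamma_0$ are therefore related by $\simeq$ at each time. The same holds for the time-reversed generators of their inverses. Formula \eqref{eq:Kv} now gives $K^\eps\simeq K^0$.
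\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ADHH} D.~Abanin, W.~De Roeck, W.~W.~Ho, F.~Huveneers. A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems. Commun. Math. Phys. 354 (2017).
\bibitem{ASS} J.~Avron, R.~Seiler, B.~Simon. Charge deficiency, charge transport and comparison of dimensions. Commun. Math. Phys. 159 (1994).
\bibitem{BBDF} S.~Bachmann, A.~Bols, W.~De Roeck, M.~Fraas. Quantization of conductance in gapped interacting systems. Ann. Henri Poincar\'e 19 (2018).
\bibitem{BCFO} S.~Bachmann, M.~Corbelli, M.~Fraas, Y.~Ogata. Tensor category describing anyons in the quantum Hall effect and quantization of conductance. arXiv:2410.04736.
\bibitem{BDDF} S.~Bachmann, W.~De Roeck, B.~Donvil, M.~Fraas. Stability of invertible, frustration-free ground states against large perturbations. Quantum 6 (2022).
\bibitem{BTW} L.~Becker, S.~Teufel, M.~Wesle. Automorphic equivalence within gapped phases of infinitely extended fermion systems. Preprint (2025).
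\bibitem{BR} O.~Bratteli, D.~W.~Robinson. Operator Algebras and Quantum Statistical Mechanics 2. Springer (1997).
\bibitem{BDL} S.~Bravyi, D.~DiVincenzo, D.~Loss. Schrieffer--Wolff transformation for quantum many-body systems. Ann. Phys. 326 (2011).
\bibitem{BHM} S.~Bravyi, M.~Hastings, S.~Michalakis. Topological quantum order: stability under local perturbations. J. Math. Phys. 51 (2010).
\bibitem{DFFR} N.~Datta, R.~Fern\'andez, J.~Fr\"ohlich, L.~Rey-Bellet. Low-temperature phase diagrams of quantum lattice systems II. Helv. Phys. Acta 69 (1996).
\bibitem{Dr} A.~Drouot. Fractional Hall conductance in quantum spin systems. arXiv:2612.10740.
\bibitem{EGS} A.~Elgart, G.~M.~Graf, J.~Schenker. Equality of the bulk and edge Hall conductances in a mobility gap. Commun. Math. Phys. 259 (2005).
\bibitem{GMP} A.~Giuliani, V.~Mastropietro, M.~Porta. Universality of the Hall conductivity in interacting electron systems. Commun. Math. Phys. 349 (2017).
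\bibitem{Ha} M.~Hastings. Lieb--Schultz--Mattis in higher dimensions. Phys. Rev. B 69 (2004).
\bibitem{HM} M.~Hastings, S.~Michalakis. Quantization of Hall conductance for interacting electrons on a torus. Commun. Math. Phys. 334 (2015).
\bibitem{HTW} J.~Henheik, S.~Teufel, T.~Wessel. Local stability of ground states in locally gapped and weakly interacting quantum spin systems. Lett. Math. Phys. 112 (2022).
\bibitem{KS} A.~Kapustin, N.~Sopenko. Hall conductance and the statistics of flux insertions in gapped interacting lattice systems. J. Math. Phys. 61 (2020).
\bibitem{Ko} W.~Kohn. Theory of the insulating state. Phys. Rev. 133 (1964).
\bibitem{M} G.~Marcelli, T.~Miyao, D.~Monaco, S.~Teufel, M.~Wesle. The colored Hofstadter butterfly as a many-body quantum Hall phase diagram. arXiv:2606.26256.
\bibitem{Mo} J.~Moser. A rapidly convergent iteration method and non-linear partial differential equations I. Ann. Scuola Norm. Sup. Pisa 20 (1966).
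\bibitem{TW} S.~Teufel, M.~Wesle. A note on Hall conductance and Hall conductivity in interacting Fermion systems. Preprint, arXiv (June 2025).
\bibitem{TWe} S.~Teufel, T.~Wessel. Lieb--Robinson bounds, automorphic equivalence and LPPL for long-range interacting fermions. arXiv:2507.03319.
\bibitem{W} M.~Wesle, G.~Marcelli, T.~Miyao, D.~Monaco, S.~Teufel. Near linearity of the macroscopic Hall current response in infinitely extended gapped fermion systems. Commun. Math. Phys. (2025).
\end{thebibliography}

\end{document}
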